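# Ergodicity of Pitman's transformation and of Toda lattices using crossings and inserted excursions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Pitman's transformation of two-sided Brownian motion with positive drift is a Bernoulli shift. The loads of its iterates at the origin are independent exponential variables, and they determine the path. The proof recovers the crossing tree from the loads, and then the time scale from the tree.

We then use the size-biased insertion of a small excursion to show that the ultra-discrete Toda lattice with exponential data is mixing. With an eigenvalue in place of the excursion, the same argument shows that the classical Toda lattice on $\mathbb Z$ is mixing in thermal equilibrium, at every temperature and pressure.

## 1. Introduction

A measure-preserving dynamics $\Phi_t$ on a probability space is *mixing* if, for all $f,g\in L^2$,
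$$\mathbb E[f\cdot g\circ\Phi_t]\to\mathbb Ef\,\mathbb Eg\qquad\text{as }t\to\infty .$$
Mixing implies ergodicity. A map is *Bernoulli* if it is isomorphic to the shift on an i.i.d. sequence, and this implies mixing. An integrable system of finitely many particles has none of these properties, because of its conserved quantities. With infinitely many particles this obstruction disappears, and the hard-rod gas, for example, has strong ergodic properties [2]. Much less is known for soliton systems. We consider three of them.

The first is Pitman's transformation, the reflection of a path in its past maximum. Croydon, Kato, Sasada and Tsujimoto [3] identified it with the box-ball system and proved that it is ergodic for simple random walks with positive drift. Brownian motion with positive drift is also invariant [3, 12, 19]. However, the reconstruction argument of [3] uses iterates whose load at the origin is exactly zero, and almost surely a Brownian path has none. As far as we know, ergodicity has remained open in this case. The analogous question for Lévy's transformation was answered in discrete time by Dubins and Smorodinsky [7], and recently in continuous time by Ling [16].

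The second is the ultra-discrete Toda lattice. Croydon and Sasada [4] found product invariant measures for discrete systems of KdV and Toda type. They proved ergodicity for the KdV type and left the Toda type open.

The third is the classical Toda lattice in thermal equilibrium. Its infinite-volume dynamics goes back to Lanford, Lebowitz and Lieb [15]. Its Gibbs ensembles were studied by Spohn [20], and the motion of its quasi-particles by Aggarwal [1]. We know of no earlier proof that it is ergodic.

We prove that the first system is Bernoulli and that the other two are mixing. Our starting point is the description of a path used by Decrouez and Jones [6]. There the spatial behavior is recorded by a crossing tree, each crossing consists of excursions followed by a direct crossing, and a canonical time scale is obtained by counting fine crossings. We show that the loads determine the crossing tree, and hence the Brownian path.

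For the ultra-discrete lattice we add one small excursion. This hardly changes the law of the path and does not disturb its coarser structure, but it shifts the labels of the particles it passes by one. For the classical lattice no tree is used, and an atom of the spectral measure plays the part of the excursion. We do not treat geometric data for the ultra-discrete lattice, or the discrete-time Toda lattice with gamma data.

Section 2 describes how Pitman's transformation is related to crossings, and Section 3 proves the Bernoulli property. The two Toda lattices are treated in Sections 4 and 5.

## 2. Pitman's transformation and the crossing tree

Fix $\mu>0$, and let $\mathcal S$ be the set of continuous $S:\mathbb R\to\mathbb R$ with $S(x)/x\to\mu$ as $x\to\pm\infty$. For $S\in\mathcal S$ put
$$M(x)=\sup_{y\le x}S(y),\qquad W=M-S,\qquad TS=2M-S .$$
Then $TS\in\mathcal S$. We call $W$ the *load*, and write $\xi_n(S)$ for the load of $T^nS$ at $0$.

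**Definition 2.1.** For $h>0$, the *window* of $S$ is $[K-h,K]$. Here $K$ is the continuous function with $S\le K\le S+h$ which is nonincreasing on intervals where $K>S$ and nondecreasing on intervals where $K<S+h$. The reflection of $S$ in the center of its window is
$$T_hS=2K-h-S\in\mathcal S .$$

The defining conditions give, for $y\le x$,
$$\min\Big\{K(y),\,h+\min_{[y,x]}S\Big\}\le K(x)\le\max\Big\{K(y),\,\max_{[y,x]}S\Big\}.\tag{2.1}$$
On $[y,\infty)$ they form the two-sided Skorokhod problem, which has a unique solution for each admissible $K(y)$ [14]. By (2.1), all these solutions equal $S$ when $S$ first reaches $S(y)+h$. Letting $y\to-\infty$ shows that $K$ exists and is unique on $\mathbb R$.

Write $\beta_n(S)\in[0,h]$ for the value of $K-S$ at $0$, computed for the path $T^nS$. The map $T_h$ is a continuous version of the finite-capacity carrier of [21]. The next lemma is the corresponding version of the commutation relations of [10].

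**Lemma 2.1.** *We have $TT_h=T_hT$ on $\mathcal S$, and for $n\ge0$,*
$$\beta_n=\min\{\xi_n,\,h-\beta_{n+1}\},\qquad \xi_n\circ T_h=\xi_n-\beta_n+\beta_{n+1}.\tag{2.2}$$

*Proof.* Let $S'=TS$, with window $[K'-h,K']$.

STEP 1. We show that $K$ equals $\tilde K=\min\{M,\,2M+h-K'\}$. Since $S'\le K'\le S'+h$, we have $S\le\tilde K\le S+h$.

At a point where $\tilde K>S$ we have $M>S$ and $K'<S'+h$. Locally $M$ is constant and $K'$ is nondecreasing, so $\tilde K$ is nonincreasing.

Now take a point where $\tilde K<S+h$. If $K'>S'$ there, then both terms of the minimum are locally nondecreasing. If $K'=S'$, then the second term equals $S+h$, so locally $\tilde K=M$, which is nondecreasing. Uniqueness gives $K=\tilde K$, which is the first identity in (2.2) for $n=0$.

STEP 2. We show that the past maximum of $Z=2K-S$ is
$$N=K+K'-M=\min\{K',M+h\}.$$
First, $N-Z=(M-K)+(K'-S')\ge0$.

Second, $N$ is nondecreasing. Indeed, suppose that $x_1<x_2$ and $N(x_2)<N(x_1)$. Then $K'(x_2)<N(x_1)\le K'(x_1)$. After the last visit of $K'$ to $N(x_1)$ before $x_2$, we have $K'<M+h\le S'+h$. So $K'$ is nondecreasing there, which is a contradiction.

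Third, $N$ is constant immediately to the right of any point where $N>Z$. If $M>K$ at that point, then locally $N=M+h$ and $M$ is constant. Otherwise $N=K'>S'$ at that point, so $K'$ is locally nonincreasing, while $N\le K'$ is nondecreasing.

Thus $N\ge Z$ increases only on $\{N=Z\}$, and $N(x)\to-\infty$ as $x\to-\infty$. This proves the claim. Hence the load of $T_hS$ is $N-Z$, and
$$TT_hS=2N-Z-h=2K'-h-S'=T_hTS.$$
Applying both steps to $T^nS$ gives (2.2). ∎

Given a lattice $\Lambda=\vartheta+h\mathbb Z$, let $\tau_i$, $i\in\mathbb Z$, be the successive times at which $S$ reaches a point of $\Lambda$ other than the one it last visited. The values $Y_i=S(\tau_i)$ form the *crossing walk*. For $h=2^{-m}$ the lattices are nested, and these walks are the generations of the crossing tree [6]. The map $T_h$ preserves the generation of scale $h$, and delays it by at most one crossing.

**Lemma 2.2.** *Suppose that no local extreme value of $S$ lies in $\Lambda$. Then $K-h<Y_i<K$ on $(\tau_i,\tau_{i+1})$. Moreover, $T_hS$ has the same crossing walk as $S$, with passage times $\tau_i'\in(\tau_i,\tau_{i+1}]$.*

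*Proof.* Suppose that $Y_i=Y_{i-1}+h$; the other case is symmetric. Applying (2.1) from the last visit to $Y_{i-1}$ gives $K(\tau_i)=Y_i$. Hence $T_hS(\tau_i)=Y_{i-1}$.

As $Y_i$ is not a local maximum value, $S$ exceeds $Y_i$ arbitrarily soon after $\tau_i$, and so does $K$. Since $|S-Y_i|<h$ on $[\tau_i,\tau_{i+1})$, (2.1) gives $Y_i<K<Y_i+h$ on $(\tau_i,\tau_{i+1})$. The path $T_hS$ lies in the window, so on this interval it can meet $\Lambda$ only at $Y_i$. Finally, $T_hS(\tau_{i+1})=Y_i$. ∎

## 3. From loads to paths

In this section $S$ is a two-sided Brownian motion with drift $\mu$ and $S(0)=0$. In statements about laws, paths which differ by a constant are identified. Put $RS(x)=-S(-x)$.

### 3.1. The law of the loads

The following form of Burke's theorem is known [12, 19]. We recall the proof, since we also need it for windows. We allow $h=\infty$, with $K=M$ and $T_\infty=T$.

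**Lemma 3.1.** *For $h\in(0,\infty]$, the path $T_hS$ has the law of $S$. The values of $K-S$ at $0$ for the paths $T_h^kS$, $k\ge0$, are i.i.d., with density proportional to $e^{-2\mu v}$ on $(0,h)$. Also, almost surely, $T^{-1}=RTR$ and $\xi_n(RS)=\xi_{-n-1}(S)$.*

*Proof.* The process $V=K-S$ is a stationary Brownian motion with drift $-\mu$, reflected at $0$ and $h$. It is reversible and has the stated marginal. The increments of $K$ are differences of boundary local times of $V$, and these are functions of its occupation measures. So $S=K-V$ is a function of $V$, and the same function applied to $V(-\,\cdot)$ gives $RT_hS$. Hence
$$(RT_hS,\,V(-\,\cdot))\overset{d}{=}(S,V).$$

It follows that $T_hS$ has the law of $S$, and that $V(0)$ is determined by the increments of $T_hS$ on $[0,\infty)$. The values for $k\ge1$ are determined by its increments on $(-\infty,0]$. This gives the independence.

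For $h=\infty$, the load of $RTS$ is $W(-\,\cdot)$. So $TRTS=RS$ and $\xi_0(RTS)=\xi_0(S)$, and the last assertions follow. ∎

### 3.2. Recovering the tree

The following procedure takes $h$, $\Lambda$ and $(\xi_n)_{n\ge0}$ as input.

```
Procedure Walk
    s = 0
    For k = 0, 1, 2, ...
        Solve β_n = min{ξ_n, h − β_{n+1}}, n ≥ 0, with β_n in [0,h]
        Output the point y_k of Λ in (s + β_0 − h, s + β_0)
        s ← s + 2β_0 − h
        ξ_n ← ξ_n − β_n + β_{n+1} for all n ≥ 0
    End For
End Procedure
```

**Theorem 3.1.** *The map $S\mapsto(\xi_n)_{n\in\mathbb Z}$ is an isomorphism between Pitman's transformation and the shift on i.i.d. exponential variables of rate $2\mu$. The variables $(\xi_n)_{n\ge0}$ determine $S$ on $(-\infty,0]$, and the variables $(\xi_n)_{n<0}$ determine $S$ on $[0,\infty)$.*

*Proof.* By Lemma 3.1, it is enough to recover $S$ on $(-\infty,0]$ from $(\xi_n)_{n\ge0}$. Put $S_k=T_h^kS$, without recentering.

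A continuous function has countably many local extreme values. By Fubini's theorem we can therefore fix $\vartheta$ such that, almost surely, for all $k$ and all $h=2^{-m}$, the lattice $\Lambda$ contains neither $S_k(0)$ nor a local extreme value of $S_k$.

STEP 1. Two solutions $\beta,\tilde\beta$ of the recursion in Walk satisfy
$$|\beta_n-\tilde\beta_n|\le\min\{\xi_n,\,|\beta_{n+1}-\tilde\beta_{n+1}|\}.$$
Hence $|\beta_n-\tilde\beta_n|\le\inf_{j\ge n}\xi_j$. By Lemma 3.1 this infimum is almost surely zero, for every $S_k$. The same inequality shows that the solution is the limit of the recursions started from $\beta_N=0$, so it is measurable.

By Lemma 2.1 and induction, pass $k$ of the loop begins with the loads of $S_k$ and with $s=S_k(0)$.

STEP 2. By Lemma 2.2, all the $S_k$ have the same crossing walk $(Y_i)$. If $i_k$ indexes the last passage time of $S_k$ before $0$, the lemma also gives
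$$y_k=Y_{i_k},\qquad i_{k+1}\in\{i_k-1,\,i_k\}.$$
By Lemma 3.1, $S_k(0)$ is a nondegenerate random walk in $k$, so it is unbounded. Thus $i_k\to-\infty$. Deleting immediate repetitions from $(y_k)$ leaves $Y_{i_0},Y_{i_0-1},\dots$. This is the crossing walk of $(S(-x))_{x\ge0}$, which we denote by $(\hat Y^h_j)_{j\ge0}$.

STEP 3. The time scale is recovered by counting crossings, as in [6, 13]. The crossing durations of the reversed path are i.i.d., with mean $h\tanh(\mu h)/\mu\sim h^2$ and variance $O(h^4)$. Fix $x>0$. By Chebyshev's inequality and the Borel–Cantelli lemma, passage time number $\lfloor x/h^2\rfloor$ tends to $x$ almost surely along $h=2^{-m}$. Hence
$$S(-x)=\lim_{m\to\infty}\hat Y^{2^{-m}}_{\lfloor4^mx\rfloor}\qquad\text{a.s.}$$
Taking $x$ rational determines the path. ∎

**Remark 3.1.** The $\xi_n$ are the queue lengths at time $0$ in a stationary series of Brownian queues [19]. So one observation of all the queue lengths reveals the whole past of the process driving the first queue.

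## 4. Inserting an excursion

A state of the ultra-discrete Toda lattice is a sequence $\omega=(Q_n,E_n)_{n\in\mathbb Z}$ of pairs of positive numbers. Its image $\Phi\omega=(Q'_n,E'_n)$ is given by
$$U_n=\sup_{j\le n}\Big(\sum_{k=j}^nQ_k-\sum_{k=j}^{n-1}E_k\Big),\qquad Q_n'=\min\{U_n,E_n\},\qquad E_n'=Q_{n+1}+E_n-Q_n' .$$

**Assumption 4.1.** The $Q_n$ and $E_n$ are independent and exponential, with rates $\alpha_1$ and $\alpha_0$ respectively, where $0<\alpha_0<\alpha_1$.

This law is preserved by $\Phi$ [4]. Write $(\sigma\omega)_n=\omega_{n-1}$.

Following [5], we encode $\omega$ by a path $S$ with slopes $\pm1$. Descent $n$ has length $Q_n$ and ends at a local minimum $m_n$. It is followed by ascent $n$, of length $E_n$. We call descents and ascents *runs*.

Since $W(m_n)=U_n$, the path $TS$ descends from $m_n$ to $m_n'=m_n+Q_n'$, and then ascends until $m_{n+1}$. So $TS$ encodes $\Phi\omega$. Note that $\Phi$ follows the labels, which move, whereas in Section 3 the origin was fixed.

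### 4.1. Motion of an excursion

Fix $h>0$. Borrowing a term from [9], call $x$ a *slot* if it is interior to a run and at distance more than $h$ from the lower end of that run. Let $S^{x,h}$ be the path obtained by inserting at $x$ a down–up excursion of depth $h$, moving everything to the right of $x$ by $2h$. The corresponding state $\omega^{x,h}$ keeps the labels on the left, so the labels on the right increase by one.

A slot $x$ on ascent $n$ is *blocked* if $W(x)=0$ and either $x=m_n'$ or $x\ge m_{n+1}-h$. The blocked slots on this ascent have Lebesgue measure at most $h\mathbf 1\{Q_{n+1}<h\}$.

Put $\psi(x)=x-h$ if $x$ is on an ascent and $W(x)>0$, and put $\psi(x)=x+h$ otherwise.

**Lemma 4.1.** *The map $\psi$ sends the unblocked slots of $S$ injectively to slots of $TS$, and $T(S^{x,h})=(TS)^{\psi(x),h}$. The label of the run containing the slot decreases by $0$ or $1$.*

*Proof.* The excursion stays below $M(x)$. So $T(S^{x,h})$ is $TS$ with an up–down excursion inserted at $x$. If $TS$ increases on $[x,x+h]$, this is the same as a down–up excursion at $x+h$. If $TS$ decreases on $[x-h,x]$, it is the same as a down–up excursion at $x-h$. There are three cases.

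- If $x$ is on descent $n$, then $[x,x+h]$ is interior to ascent $n-1$ of $TS$.
- If $x$ is on ascent $n$ and $W(x)>0$, then $[x-h,x]$ is interior to descent $n$ of $TS$.
- If $x$ is on ascent $n$, is unblocked and has $W(x)=0$, then $[x,x+h]$ is interior to ascent $n$ of $TS$.

In each case $\psi(x)$ is a slot. The direction of $TS$ at $\psi(x)$ determines the sign of $\psi(x)-x$, so $\psi$ is injective. ∎

### 4.2. Mixing

Marking an excursion biases the law by the number of excursions. As with the size-biased trees of [6, 17], the marked object can be constructed directly.

**Theorem 4.1.** *Under Assumption 4.1, $\Phi$ is mixing. More precisely, if $|f|,|g|\le1$ depend only on the coordinates $|n|\le r$, where $r\ge1$, then*
$$|\operatorname{Cov}(f,g\circ\Phi^t)|\le Cr^{1/2}t^{-1/24},$$
*where $C$ depends only on $\alpha_0$ and $\alpha_1$.*

*Proof.* Take $t$ large, and put $L=\lceil t^{7/8}\rceil$ and $\varepsilon=t^{-5/8}$. We first show that, whenever $r\le L$,
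$$\big|\mathbb E[f\cdot g\circ\Phi^t]-\mathbb E[f\cdot g\circ\sigma\circ\Phi^t]\big|\le Ct^{-1/8}.\tag{4.1}$$

STEP 1. Inserting an excursion at distance $y$ from the start of descent $n$ replaces $Q_n$ by the three runs $(y+h,\,h,\,Q_n-y)$. This change of variables has Jacobian $1$, and its image is $\{E_n<\min(Q_n,Q_{n+1})\}$. It multiplies the density by
$$\kappa(h)=\alpha_0\alpha_1e^{-(\alpha_0+\alpha_1)h}.$$

Let $\nu$ be the measure $\kappa(h)\,dx\,dh$ on the pairs for which $h<\varepsilon$ and $x$ is a slot on one of the descents $r+1,\dots,r+L$. Let $\mathcal N$ count the $n$ in this range with $E_n<\min(Q_n,Q_{n+1},\varepsilon)$. Then, for bounded $F$,
$$\mathbb E[\mathcal NF]=\mathbb E\int F(\omega^{x,h})\,d\nu .$$

Both $\mathcal N$ and the total mass $|\nu|$ have mean $Lp$, where $p\asymp\varepsilon$. The indicators in $\mathcal N$ are $1$-dependent, so $\operatorname{Var}\mathcal N\le3Lp$. Also $\operatorname{Var}|\nu|\le CL\varepsilon^2$. Hence, for $|F|\le1$,
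$$\Big|\mathbb EF-\frac1{Lp}\mathbb E\int F(\omega^{x,h})\,d\nu\Big|+\mathbb E\Big|\frac{|\nu|}{Lp}-1\Big|\le Ct^{-1/8}.\tag{4.2}$$

STEP 2. Write $Q_k(s)$ and $m_k(s)$ for the quantities belonging to $T^sS$. Follow the slot by Lemma 4.1, through positions $x_0,x_1,\dots$.

For fixed $h$, each step is an injective piecewise translation, so it preserves Lebesgue measure. Thus the starting slots which are first blocked at step $s<t$ have measure at most
$$h\cdot\#\{k:\ r-t<k\le r+L+1,\ Q_k(s)<h\}.$$
By invariance of the law, this has mean at most $Cth^2$. Summing over $s$ and integrating over $h$ gives
$$\frac1{Lp}\,\mathbb E\,\nu(\text{blocked before step }t)\le\frac{Ct^2\varepsilon^2}{L}\le Ct^{-1/8}.$$

STEP 3. A slot which is not blocked before step $t$ has $x_t\le m_{r+L}(0)+\varepsilon t$. Descent $-r-1$ of $T^tS$ starts at
$$m_{-r-1}(t-1)=m_{-r-1}(0)+\sum_{s=1}^{t-1}Q_{-r-1}(s).$$
By Chebyshev's inequality there is a constant $C_1$ such that $m_{r+L}(0)-m_{-r-1}(0)+\varepsilon t\le C_1L$, except with probability $C/L$.

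If the displayed sum is at most $C_1L$, then at least half its terms are at most $2C_1L/(t-1)$. By invariance and Markov's inequality, this has probability at most $CL/t$.

So, outside an event of probability $Ct^{-1/8}$, every unblocked excursion ends to the left of descent $-r-1$. In that case
$$f(\omega^{x,h})\,g(\Phi^t\omega^{x,h})=f(\omega)\,g(\sigma\Phi^t\omega).$$
Together with (4.2) and Step 2, this proves (4.1).

STEP 4. Let $D=\lceil t^{1/12}\rceil$. We may assume $r\le D$, since otherwise the stated bound is trivial. Apply (4.1) to $g\circ\sigma^j$ for $0\le j<D$. This lets us replace $g$ by
$$\bar g=\frac1D\sum_{j<D}g\circ\sigma^j$$
at a cost of $CDt^{-1/8}$. By independence, $\operatorname{Var}\bar g\le(4r+1)/D$. The bound follows, and mixing follows by approximation in $L^2$. ∎

## 5. From excursions to eigenvalues

In Flaschka's variables $a_k>0$ and $b_k\in\mathbb R$, the classical Toda lattice is
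$$\dot a_k=\tfrac12a_k(b_{k+1}-b_k),\qquad\dot b_k=a_k^2-a_{k-1}^2,\qquad k\in\mathbb Z.\tag{5.1}$$

**Assumption 5.1.** The variables are independent, $b_k$ is standard normal, and $a_k^2$ has the gamma distribution with shape $\theta>0$ and rate $1$.

Every thermal equilibrium reduces to this one, by rescaling $a$, $b$ and time and adding a constant to $b$. There is an almost everywhere defined flow $\Phi_t$ which preserves this law and whose trajectories solve (5.1); see [1, 15].

Throughout the section $t\to\infty$, and
$$u=\sqrt{\log t},\qquad n=\lceil1000\,ut\rceil,\qquad 2n\le N\le3n .$$
For random quantities, $o(\cdot)$ and $O(\cdot)$ are meant in probability, uniformly in $N$. We renumber the sites so that the origin becomes site $n$.

Let $J_N$ be the symmetric tridiagonal matrix with diagonal $b_1,\dots,b_N$ and off-diagonal $a_1,\dots,a_{N-1}$. Let $J_N(s)$ be its evolution under (5.1) with $a_0=a_N=0$. Write $\rho=\sum_iw_i\delta_{\lambda_i}$ for the spectral measure of $J_N$ at the first basis vector $e_1$. We use two classical facts.

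- The spectral measure of $J_N(s)$ is proportional to $e^{sx}\rho(dx)$ (Moser [18]). In particular, the spectrum is conserved.
- The map $J_N\mapsto\rho$ is a bijection onto the probability measures with $N$ atoms. With the $\lambda_i$ ordered, its Jacobian is given by (Dumitriu and Edelman [8])
$$\prod_{k\le N}db_k\prod_{k<N}\frac{d(a_k^2)}{a_k^2}=d\lambda_1\cdots d\lambda_N\,\frac{dw_1\cdots dw_{N-1}}{w_1\cdots w_N}.\tag{5.2}$$

**Lemma 5.1.** *Within any fixed distance of site $n$, the entries of $J_N(s)$ differ from those of the infinite solution by $o(1)$, uniformly in $0\le s\le t$.*

*Proof.* For the infinite solution, $\exp((a_k^2+b_k^2)/4)$ and its time derivative are integrable and stationary. So its supremum over a unit time interval is integrable. A union bound shows that, with probability tending to $1$, all entries at sites $1,\dots,N$ are at most $4u$ in absolute value up to time $t$. Then $\|J_N(s)\|=\|J_N\|\le12u$.

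Let $\delta_d(s)$ be the largest discrepancy at the sites $1+d,\dots,N-d$. We have $\delta_0\le24u$, and (5.1) gives $\delta_d(s)\le48u\int_0^s\delta_{d-1}$. Hence $\delta_d(s)\le24u(48ut)^d/d!$, which tends to $0$ for $d=\lfloor n/2\rfloor$. ∎

### 5.1. Adding an atom

Write $J=J_N$. For $\lambda$ outside its spectrum and $\gamma>0$, let $J^*$ be the matrix of size $N+1$ whose spectral measure is proportional to $\rho+\gamma\delta_\lambda$. This is the double commutation of [11]. We derive the formulas that we need.

Let $P_k(x,s)$ be the characteristic polynomial of the leading $k\times k$ block of $J(s)$. These are the monic orthogonal polynomials of $e^{sx}\rho(dx)$. For $k<N$ their squared norms are
$$H_k(s)=a_1(0)^2\cdots a_k(0)^2\exp\int_0^sb_{k+1}.$$
Put
$$\varphi_{k+1}(s)=\big(\gamma e^{\lambda s}/H_k(s)\big)^{1/2}P_k(\lambda,s),\qquad G_k=1+\sum_{j=1}^k\varphi_j^2 .$$
Then $a_k\varphi_{k+1}=(\lambda-b_k)\varphi_k-a_{k-1}\varphi_{k-1}$ for $k<N$.

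By checking orthogonality to $P_0,\dots,P_{k-1}$, we see that the monic polynomials of $J^*(s)$ are
$$P_k^*(x)=P_k(x)-\frac{\gamma e^{\lambda s}P_k(\lambda)}{G_k}\sum_{j<k}\frac{P_j(\lambda)P_j(x)}{H_j},\qquad k\le N .$$
Their squared norms are $H_k+\gamma e^{\lambda s}P_k(\lambda)^2/G_k$, where $H_N=0$. Comparing norms and second coefficients gives, for $k<N$ and at every time,
$$a_k^{*2}=a_k^2\,\frac{G_{k-1}G_{k+1}}{G_k^2},\qquad b_k^*=b_k+\frac{a_k\varphi_k\varphi_{k+1}}{G_k}-\frac{a_{k-1}\varphi_{k-1}\varphi_k}{G_{k-1}}.\tag{5.3}$$

At time $0$ we also have $(\lambda-J)\varphi=(\gamma/H_{N-1})^{1/2}P_N(\lambda)e_N$. With the norms of $P^*_N$ and $P_0^*$, this gives
$$\Delta:=\frac{\prod_{k\le N}a_k^{*2}}{\prod_{k<N}a_k^2}=\frac{G_N-1}{(1+\gamma)G_N}\,\|(\lambda-J)^{-1}e_N\|^{-2}.\tag{5.4}$$
By the Cauchy–Schwarz inequality,
$$\|(\lambda-J)^{-1}e_N\|^{-2}\le\|(\lambda-J)e_N\|^2=(\lambda-b_N)^2+a_{N-1}^2.\tag{5.5}$$

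The density of $J_N$ with respect to (5.2) is
$$(2\pi)^{-N/2}\,\Gamma(\theta)^{1-N}\Big(\prod_{k<N}a_k^2\Big)^\theta e^{-\operatorname{tr}J_N^2/2}.$$
The measure on the weights in (5.2) is Lebesgue measure on their logarithmic ratios. So, with $c_\theta=(2\pi)^{-1/2}/\Gamma(\theta)$, we have for $F\ge0$
$$\mathbb E\sum_{i=1}^{N+1}F(J_{N+1},\lambda_i)=c_\theta\,\mathbb E\iint F(J_N^*,\lambda)\,\Delta^\theta e^{-\lambda^2/2}\,d\lambda\,\frac{d\gamma}\gamma .\tag{5.6}$$
This replaces the size-biasing identity of Section 4.

### 5.2. Choosing the atom

We insert a fast soliton, which lies to the right of site $n$ at time $0$ and to its left at time $t$. Let $\chi=\mathbb E\log a_1^2$. For $\lambda_0\in[u,2u]$ put
$$I=[\lambda_0,\lambda_0+1/u],\qquad y_0=n(2\log\lambda_0-\chi),\qquad \mathcal Y=[y_0+\lambda_0t/3,\ y_0+2\lambda_0t/3].$$

Let $\nu$ be the measure $c_\theta\lambda^{2\theta}e^{-\lambda^2/2}d\lambda\,dy$ on $I\times\mathcal Y$. Its mass is $t^{1/2+o(1)}$ when $\lambda_0=u$, and $t^{-1+o(1)}$ when $\lambda_0=2u$. By continuity we can fix $\lambda_0$ so that the mass is $u$.

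Now draw $(\lambda,y)$ from $\nu/u$, independently of $J$. The density of $\lambda$ is $O(u)$. Put
$$\gamma=\rho(I^c)\,e^{-y}.$$
Since $\rho(I)\le(b_1^2+a_1^2)/\lambda_0^2$, we have $\log\gamma=-y+o(1)$, and $\gamma\to0$. We discard the event $\rho(I^c)=0$, whose probability tends to $0$.

**Lemma 5.2.** *With probability tending to $1$, $\lambda$ is at distance at least $u^{-4}$ from the spectrum of $J$. On this event, if the entries of $J(s)$ within distance $9$ of site $j$ are at most $u^{1/4}$ in absolute value, then*
$$\|\lambda(\lambda-J(s))^{-1}e_j-e_j\|\le Cu^{-3/4}.\tag{5.7}$$

*Proof.* At time $0$ write $G_N=1+\gamma B$, where $B\ge1$ does not depend on $\gamma$. The first factor in (5.4) is at most $\min\{1,\gamma^{-1},\gamma B\}$, and
$$\int_0^\infty\min\{1,\gamma^{-1},\gamma B\}^\theta\,\frac{d\gamma}\gamma=\log B+\frac2\theta .$$
The three-term recurrence gives
$$\log B\le\log N+2\sum_{k<N}\log_+\frac{|\lambda|+|b_k|+a_{k-1}}{a_k}.$$
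For $|\lambda|\le3u$, the right side has $L^2$ norm $O(n\log u)$.

Use these bounds and (5.5) in (5.6), with $N-1$ in place of $N$. The weight $\lambda^{2\theta}e^{-\lambda^2/2}$ varies by a bounded factor within distance $1/u$ of $I$, and $n\asymp|\mathcal Y|$. So the expected number of eigenvalues of $J_N$ in this range is $O(u\log u)$. The probability that $\lambda$ is within $u^{-4}$ of one of them is therefore $O(u^{-2}\log u)$.

For (5.7), write
$$\lambda(\lambda-J)^{-1}e_j=\sum_{i=0}^7(J/\lambda)^ie_j+\lambda(\lambda-J)^{-1}(J/\lambda)^8e_j,$$
with $J=J(s)$. We have $\|(J/\lambda)^ie_j\|\le(3u^{-3/4})^i$ for $i\le8$, and $\|\lambda(\lambda-J)^{-1}\|\le3u^5$. ∎

**Lemma 5.3.** *There is a $c>0$ such that, for each fixed $r$, the following hold with probability tending to $1$:*

(a) $\varphi_k(0)^2\le e^{-cn}$ *for all* $k\le n+r$;

(b) $\varphi_N(0)^2\ge e^{cn}$;

(c) $\varphi_k(t)^2\ge e^{cn}$ *for* $|k-n|\le r$.

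*Proof.* Let $s\in\{0,t\}$, and let $z_1,\dots,z_k$ be the zeros of $P_k(\cdot,s)$. Then $\sum_j z_j^2\le\operatorname{tr}J^2=O(n)$, so $\sum_j|z_j|=O(n)$. Also
$$\log|P_k(\lambda,s)|=k\log\lambda_0+\sum_j\log|1-z_j/\lambda|+O(n/u^2).$$
The sum is at most $\sum_j|z_j|/\lambda=o(n)$, simultaneously for all $k$.

For any given $k$, the sum is also at least $-o(n)$. The zeros with $|z_j|\le\lambda_0/2$ contribute at least $-2\sum_j|z_j|/\lambda$. There are $O(n/u^2)$ other zeros. For each of them, the negative part of $\log|1-z_j/\lambda|$ has mean $O(\log u)$ over $\lambda$.

The law of large numbers gives $\sum_{j\le k}\log a_j(0)^2=k\chi+o(n)$, uniformly in $k$. Therefore
$$\log\varphi_{k+1}(s)^2=(k-n)(2\log\lambda_0-\chi)-(y-y_0)+\lambda s-\int_0^sb_{k+1}+o(n)$$
for any given $k$, and the upper bound holds for all $k$ simultaneously.

Now $\lambda_0t/3\le y-y_0\le2\lambda_0t/3$, $\lambda_0t\asymp n$ and $2\log\lambda_0-\chi\to\infty$. This gives (a) and (b). For $k$ near $n$ we have $\int_0^tb_{k+1}=O(t)=o(n)$, by Lemma 5.1 and stationarity. This gives (c). ∎

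The next lemma corresponds to Lemma 4.1.

**Lemma 5.4.** *For $k$ within a fixed distance of $n$,*
$$(a_k^*,b_k^*)(0)=(a_k,b_k)(0)+o(1),\qquad(a_k^*,b_k^*)(t)=(a_{k-1},b_{k-1})(t)+o(1).$$

*Proof.* The first statement follows from (5.3) and Lemma 5.3(a).

Now work at time $t$. By Lemma 5.1 the entries near site $n$ are tight, so (5.7) applies there with probability tending to $1$. Let $\eta=u^{-3/4}$ and $\varphi^{(k)}=(\varphi_1,\dots,\varphi_k,0,\dots,0)$. Then
$$(\lambda-J)\varphi^{(k)}=a_k\varphi_{k+1}e_k-a_k\varphi_ke_{k+1}.$$
With $\zeta=a_k\varphi_{k+1}/\lambda$, (5.7) gives
$$\|\varphi^{(k)}-\zeta e_k\|\le C\eta(|\zeta|+|\varphi_k|).$$
The $k$th coordinate shows that $\zeta=\varphi_k(1+O(\eta))$. The other coordinates then show that $\|\varphi^{(k-1)}\|=O(\eta)|\varphi_k|$. Using Lemma 5.3(c) and the recurrence, we get
$$G_k=\varphi_k^2(1+O(\eta^2)),\qquad a_k\varphi_{k+1}=\big(\lambda-b_k+O(u^{-1/2})\big)\varphi_k .$$

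Since $\lambda\eta^2\to0$, it follows that $a_k\varphi_k\varphi_{k+1}/G_k=\lambda-b_k+o(1)$. Also $a_k^2G_{k+1}/G_k=\lambda^2(1+o(1))$. Substituting these relations, at $k$ and at $k-1$, into (5.3) gives the second statement. ∎

### 5.3. Mixing

It remains to see that the added atom cannot be detected.

**Lemma 5.5.** *For some $N=N(t)\in[2n,3n)$, the total variation distance between the laws of $J_N^*$ and $J_{N+1}$ tends to $0$.*

*Proof.* By (5.4), Lemma 5.3(b) and (5.7) at site $N$, we have $\Delta/\lambda^2\to1$ in probability. By (5.5), $\Delta/\lambda^2\le(1+|b_N|+a_{N-1})^2$. So $(\Delta/\lambda^2)^\theta\to1$ in $L^1$.

Let $\mathcal N(J)$ count the atoms $\lambda_i\in I$ with $\log(\rho(I^c)/w_i)\in\mathcal Y$. Adding an atom in $I$ leaves these ratios unchanged, so $\mathcal N(J^*)=\mathcal N(J)+1$. Put $X_N=\mathcal N(J_N)/u$. From (5.6), uniformly in $N$ and in $|F|\le2$,
$$\mathbb E[X_{N+1}F(J_{N+1})]=\mathbb EF(J_N^*)+o(1).\tag{5.8}$$

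Let $\ell(x)=\min\{x,2\}$. Taking $F=1$ and $F=\ell(\mathcal N/u)$ in (5.8) gives
$$\mathbb E\big[(X_{N+1}-1)(\ell(X_{N+1})-1)\big]=\mathbb E\ell(X_N)-\mathbb E\ell(X_{N+1})+o(1).$$
The left side is nonnegative. The right side telescopes, so its average over $2n\le N<3n$ is $o(1)$. Hence the left side is $o(1)$ for some choice of $N$.

For $x\ge0$ we have $(x-1)(\ell(x)-1)=|x-1|\min\{|x-1|,1\}$. So $\mathbb E|X_{N+1}-1|\to0$ for this $N$, and (5.8) completes the proof. ∎

**Theorem 5.1.** *For every $\theta>0$, the Toda flow on $\mathbb Z$ is mixing, and hence ergodic, under the thermal equilibrium of Assumption 5.1.*

*Proof.* Let $f$ and $g$ be bounded Lipschitz functions of finitely many coordinates, and take $N$ from Lemma 5.5. Using Lemmas 5.1, 5.5, 5.4 and 5.1 in turn,
$$\begin{aligned}\mathbb E[f\cdot g\circ\Phi_t]&=\mathbb E[f(J_{N+1})\,g(J_{N+1}(t))]+o(1)\\&=\mathbb E[f(J_N^*)\,g(J_N^*(t))]+o(1)\\&=\mathbb E[f(J_N)\,g(\sigma J_N(t))]+o(1)\\&=\mathbb E[f\cdot g\circ\sigma\circ\Phi_t]+o(1).\end{aligned}$$
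Apply this to $g\circ\sigma^j$ for $0\le j<D$, with $D$ fixed. Since $\Phi_t$ preserves the law,
$$\limsup_{t\to\infty}|\operatorname{Cov}(f,g\circ\Phi_t)|\le\|f\|_2\,\Big\|\frac1D\sum_{j<D}g\circ\sigma^j-\mathbb Eg\Big\|_2 .$$
The right side tends to $0$ as $D\to\infty$, because the sites are i.i.d. Such functions $f$ and $g$ are dense in $L^2$. ∎

We do not know whether either Toda lattice is Bernoulli.
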